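\documentclass[11pt,a4paper]{report}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2.7cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[chapter]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}{Question}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}

\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Emb}{\operatorname{Emb}}
\newcommand{\K}{\mathcal K}
\newcommand{\Cl}{\mathcal C}
\newcommand{\oC}{\overrightarrow{\mathcal C}}
\newcommand{\M}{\mathbf M}
\newcommand{\N}{\mathbf N}
\def\Fraisse{Fra\"{\i}ss\'e}

\title{Hereditarily Primitive Classes of\\ Edge-Labelled Graphs Are Ramsey}
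\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Ne\v set\v ril showed that Ramsey classes have the amalgamation property. We prove a converse for binary languages. Consider any amalgamation class of complete graphs with edges labelled from a finite set, and assume that its \Fraisse{} limit is infinite. The linear orderings of its members form a Ramsey class if and only if the limit has no algebraicity and every $1$-type over a finite set is primitive. The condition remains sufficient in an arbitrary finite binary language, provided that no such type carries a definable partial order. Thus the Ramsey expansion conjecture, recently refuted in arity four, holds for all binary homogeneous structures which have no algebraicity, weakly eliminate imaginaries and do not have the strict order property. The proof uses no classification and makes no assumption on the forbidden substructures.
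\end{abstract}

\chapter*{Introduction}

Kone\v cn\'y's thesis~\cite{Kon18}, based on joint work with Aranda et al.~\cite{Aranda}, shows that the primitive $3$-constrained classes in Cherlin's catalogue of metrically homogeneous graphs become Ramsey when a linear order is added. The proof depends closely on the inequalities which define these classes. Its conclusion, however, is the same as for graphs, for $K_n$-free graphs and for ordinary metric spaces. This paper answers the question behind all these results: ``Which amalgamation classes of edge-labelled graphs need nothing more than a linear order to become Ramsey?''

There are two familiar obstacles, algebraic closures and definable equivalence relations. We prove that there are no others.

\section*{Organization of the paper}
Chapter~\ref{ch:history} reviews earlier work, and Chapter~\ref{ch:prelim} introduces our hypotheses. Chapter~\ref{ch:retract} defines the auxiliary classes used in the proof and shows how to split them into simpler layers. Chapter~\ref{ch:layer} proves that adding a sufficiently simple layer preserves the Ramsey property. Chapter~\ref{ch:depth} bounds the length of chains in which one label forces another. These results are combined in Chapter~\ref{ch:main}.

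\section*{Outline of the results}
Call a homogeneous structure \emph{hereditarily primitive} if, for every finite set $S$ of vertices, all orbits of the pointwise stabiliser of $S$ outside $S$ are infinite and primitive. Call it \emph{orderless} if none of these orbits carries a nontrivial invariant partial order. The second condition is automatic when all binary relations are symmetric. Our main results, Theorems~\ref{thm:main} and~\ref{thm:iff}, say the following.

\begin{theorem*}
Let $\Cl$ be an amalgamation class in a finite binary language with an infinite \Fraisse{} limit $\M$, and let $\oC$ be the class of all linear orderings of members of $\Cl$.
\begin{enumerate}
\item If $\M$ is hereditarily primitive and orderless, then $\oC$ is Ramsey.
\item If $\Cl$ consists of edge-labelled complete graphs, then $\oC$ is Ramsey if and only if $\M$ is hereditarily primitive. In that case $\oC$ also has the expansion property.
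\end{enumerate}
\end{theorem*}

The usual approach is to find a procedure which fills in the missing labels of a partial structure, and to bound the size of the obstacles to it. For an arbitrary amalgamation class we have no such procedure, so we work directly with amalgamation.

We first split the vertices into many layers. Inside each layer we discard labels which can always be replaced by others. For triangle-free graphs this makes the layers independent. By Ramsey's theorem it is enough to treat the layered class. Every label which survives inside a layer is \emph{forced}: some finite configuration leaves no other choice for it.

Next we add the layers one at a time. If the labels inside the new layer are forced by vertices of the earlier layers alone, we show that the Ramsey property is preserved. If they are not, we drop the later layers and split the new layer again.

It remains to see that this process stops. Many successive splittings would produce a long chain of labels, each forcing the previous one. Since there are finitely many labels, the hypotheses let us close a long chain into a cycle. The labels on such a cycle could be changed all together but not one at a time, and this contradicts hereditary primitivity.

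\chapter{History and background}\label{ch:history}

\section{Homogeneous structures and Ramsey classes}
A countable relational structure is \emph{homogeneous} if each isomorphism between finite substructures is the restriction of an automorphism. In a finite language, \Fraisse{}'s theorem matches these structures with \emph{amalgamation classes}: classes of finite structures closed under isomorphisms and substructures, with the joint embedding and amalgamation properties. An amalgam is \emph{strong} if its two factors meet only in the prescribed common part. See~\cite{Cameron} for background.

Write $C\longrightarrow(B)^A_r$ if every $r$-colouring of the set $\Emb(A,C)$ of embeddings is constant on $f\circ\Emb(A,B)$ for some $f\in\Emb(B,C)$. A member $A$ of a class is a \emph{Ramsey object} if such a $C$ exists in the class for every $B$ in the class and every $r$. The class is \emph{Ramsey} if all its members are Ramsey objects. By iteration, finitely many Ramsey objects can be treated simultaneously. By compactness, in an amalgamation class one may replace $C$ by the \Fraisse{} limit.

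We use the following two results only for the converse direction and for a corollary.

\begin{theorem}[Ne\v set\v ril~\cite{Nes05}]\label{thm:nes}
A Ramsey class with the joint embedding property has the amalgamation property.
\end{theorem}

A topological group is \emph{extremely amenable} if each of its continuous actions on a nonempty compact Hausdorff space has a fixed point. This property passes to open subgroups~\cite{BPT}.

\begin{theorem}[Kechris, Pestov and Todor\v cevi\'c~\cite{KPT}]\label{thm:kpt}
Let $\Cl$ be a strong amalgamation class with limit $\M$, and let $(\M,<)$ be the limit of $\oC$. If $\oC$ is Ramsey, then $\Aut(\M,<)$ is extremely amenable. If $\oC$ also has the expansion property, then the universal minimal flow of $\Aut(\M)$ is the space of all linear orders on $M$.
\end{theorem}

Here the \emph{expansion property} means that for each $B\in\Cl$ there is $C\in\Cl$ such that every ordering of $B$ embeds into every ordering of $C$.

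\section{Expansions}
Ne\v set\v ril and R\"odl~\cite{NR77} proved that free amalgamation classes become Ramsey after adding a linear order; see also~\cite{AH}. Ne\v set\v ril~\cite{Nes07} did the same for metric spaces. Hubi\v cka and Ne\v set\v ril~\cite{HN} gave a general sufficient condition in terms of completions of partial structures. It was verified for metrically homogeneous graphs from Cherlin's catalogue~\cite{Cherlin} in~\cite{Aranda,Kon18}, and for a large family of semigroup-valued metric spaces in~\cite{Kon19}. These are the results closest to ours. Each starts from a known rule for choosing the missing relations. The survey~\cite{HK} describes further examples.

Bodirsky, Pinsker and Tsankov~\cite{BPT} asked whether every homogeneous structure in a finite relational language has a homogeneous Ramsey expansion in a finite relational language. The analogue for $\omega$-categorical structures fails~\cite{EHN}. Very recently Bodirsky, Hubi\v cka and Kone\v cn\'y~\cite{BHK} answered the original question negatively, using a quaternary relation. They left the following case open.

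\begin{question}[{\cite[Question 1]{BHK}}]\label{q:binary}
Is the answer positive for languages of arity at most two?
\end{question}

We do not settle Question~\ref{q:binary} in full. Our theorem shows that a counterexample must have algebraicity, or else a nontrivial definable equivalence relation or partial order on a $1$-type over a finite set.

Some of our tools have classical sources. The use of Ramsey's theorem on layers in Lemma~\ref{lem:split} is the opening step of the partite construction~\cite{NR89}. Choosing a vertex as a function of its neighbourhood, as in Lemma~\ref{lem:layer}, goes back to proofs of the induced Ramsey theorem for bipartite graphs. Discarding replaceable labels is analogous to the dismantling of graphs~\cite{NW}.

\chapter{Preliminaries}\label{ch:prelim}

Throughout, $\M$ is a countably infinite homogeneous structure in a finite relational language of arity at most two, $M$ is its vertex set and $\Cl$ is its class of finite substructures, up to isomorphism. Put $G=\Aut(\M)$, and let $G_S$ be the pointwise stabiliser of a finite set $S$.

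Let $\Sigma$ be the finite set of orbits of $G$ on ordered pairs of distinct vertices. We call its elements \emph{labels}, write $d(x,y)$ for the label of $(x,y)$, and write $\lambda^{-1}$ for the converse of $\lambda$. We say that $\Cl$ is a class of \emph{edge-labelled complete graphs} if $G$ is transitive and $\lambda=\lambda^{-1}$ for all $\lambda\in\Sigma$.

An \emph{orbit over $S$} is an orbit of $G_S$ on $M\setminus S$. We write $x\equiv_S y$ if $x$ and $y$ lie in the same orbit over $S$. In particular, this notation implies $x,y\notin S$. As the language is binary, $x\equiv_S y$ holds exactly when $x\equiv_\emptyset y$ and $d(x,s)=d(y,s)$ for all $s\in S$. Consequently,
\begin{equation}\label{eq:binary}
x\equiv_S y\ \text{ and }\ x\equiv_T y\quad\Longrightarrow\quad x\equiv_{S\cup T}y.
\end{equation}

\begin{definition}
The structure $\M$ is \emph{hereditarily primitive} if, for every finite $S$, every orbit $O$ over $S$ is infinite and has no $G_S$-invariant equivalence relations other than equality and $O^2$. It is \emph{orderless} if equality is the only $G_S$-invariant partial order on each such orbit.
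\end{definition}

If both conditions hold, then the only $G_S$-invariant reflexive and transitive relations on $O$ are equality and $O^2$. An edge-labelled complete graph is always orderless, because $G_S$ can exchange any two vertices of $O$.

\begin{example}
In a free amalgamation class, any two vertices of $O$ are both unrelated to some third vertex of $O$. Moreover, if a label occurs in $O$, then there is a directed path in $O$ with two edges of that label whose ends are unrelated. Both conditions follow.

Now consider all metric spaces with distances in $\{0,\dots,\delta\}$, where $\delta\geq2$. An orbit whose distance from $S$ is $m$ is the universal homogeneous integer-valued space of diameter $\min(\delta,2m)$. An invariant equivalence relation containing a nonzero distance contains the distance $1$, and hence all distances. So this class is hereditarily primitive too.
\end{example}

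The following lemma is standard.

\begin{lemma}[Generation Lemma]\label{lem:gen}
If $\M$ is hereditarily primitive, then $\langle G_S,G_T\rangle=G_{S\cap T}$ for all finite $S,T\subseteq M$.
\end{lemma}
\begin{proof}
Put $U=S\cap T$ and use induction on $|S\mathbin\triangle T|$. We may assume that neither set contains the other.

Suppose that $S=U\cup\{s\}$ and $T=U\cup\{t\}$. By primitivity $G_S$ is a maximal subgroup of $G_U$. It does not contain $G_T$, since the orbit of $s$ over $T$ is infinite. So the two groups generate $G_U$.

Otherwise, say $|S\setminus T|\geq2$, and pick $s\in S\setminus T$. By induction $G_S$ and $G_{T\cup\{s\}}$ generate $G_{U\cup\{s\}}$, and this group together with $G_T$ generates $G_U$.
\end{proof}

\begin{remark*}
Conversely, suppose that all orbits over finite sets are infinite and that the conclusion of the lemma holds. A subgroup of $G_S$ which contains $G_{S\cup\{x\}}$ and moves $x$ to $x'\ne x$ also contains $G_{S\cup\{x'\}}$, so it equals $G_S$. Thus hereditary primitivity is the usual group-theoretic form of ``no algebraicity and weak elimination of imaginaries''; compare~\cite{JT}. Also, a nontrivial invariant partial order on an orbit has infinite chains. So every $\M$ without the strict order property is orderless.
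\end{remark*}

\chapter{Retract classes}\label{ch:retract}

In this chapter and the next we assume only that all orbits over finite sets are infinite. We need a family of ordered classes in which one can name vertices, omit some kinds of vertices and discard labels.

\section{Definition and basic properties}
Fix the following data:
\begin{itemize}
\item a finite linearly ordered set $Z\subseteq M$ of \emph{parameters};
\item a finite set of \emph{sorts}, each prescribing an orbit over $Z$ and one of the $|Z|+1$ gaps in the order of $Z$ (different sorts may prescribe the same);
\item an idempotent map $\rho_{pq}\colon\Sigma\to\Sigma$ for each ordered pair of sorts $p,q$.
\end{itemize}
A \emph{configuration} is a finite set $A\subseteq M\setminus Z$ with a sort assigned to each vertex and a linear order on $Z\cup A$ extending that of $Z$. Each vertex must lie in the orbit and the gap prescribed by its sort. For vertices $x<y$ of sorts $p,q$, put
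\[\rho_{xy}=\rho_{pq},\qquad \rho_{yx}(\lambda)=\rho_{pq}(\lambda^{-1})^{-1}.\]

\begin{definition}[Retract class]
Suppose that every configuration $A$ has a \emph{retraction}: an injection $x\mapsto\tilde x$ from $A$ to $M\setminus Z$ such that
\[\tilde x\equiv_Z x\quad\text{and}\quad d(\tilde x,\tilde y)=\rho_{xy}(d(x,y))\quad\text{for }x\neq y.\]
The configurations in which every label $d(x,y)$ is fixed by $\rho_{xy}$ then form a \emph{retract class}.
\end{definition}

We regard the members of a retract class $\K$ as finite structures with sorts, labels and an order, up to isomorphism. The image of a retraction, with the sorts and order carried over, belongs to $\K$. By homogeneity, isomorphisms between members are induced by $G_Z$. Hence any extension of a given member $A\subseteq M$ can be realised in $M$ without moving $Z\cup A$. We shall do so without further comment.

\begin{observation}
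Every retract class is a strong amalgamation class.
\end{observation}
\begin{proof}
Let $B_1,B_2\in\K$ extend $A$, which may be empty. Since orbits over finite sets are infinite, we can move the vertices of $B_2\setminus A$ off $B_1$ one by one, using $G_{Z\cup A}$. Extend the two orders to a linear order and take a retraction of $B_1\cup B_2$. This changes no label inside $B_1$ or $B_2$.
\end{proof}

\begin{observation}\label{obs:replace}
Let $A\in\K$, $u\in A$ and $W\subseteq A\setminus\{u\}$. Put $S=(Z\cup A)\setminus(W\cup\{u\})$. If $v\equiv_S u$ and $v\notin W$, then there is $\tilde v\equiv_S u$ outside $W$ such that
\[d(\tilde v,w)=\rho_{uw}(d(v,w))\qquad(w\in W).\]
Replacing $u$ by $\tilde v$, with the same sort and position, gives a member of $\K$.
\end{observation}
\begin{proof}
Replace $u$ by $v$ and take a retraction. Only the labels between $v$ and $W$ can change. By homogeneity the retraction can be chosen to fix $A\setminus\{u\}$.
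\end{proof}

\begin{definition}[Forcing]
Let $u,w$ be distinct vertices of $A\in\K$, put $S=(Z\cup A)\setminus\{u,w\}$, and let $L\subseteq\Sigma$. We say that $A$ \emph{forces $L$ on $(u,w)$} if $d(v,w)\in L$ for every $v\in M\setminus\{w\}$ with $v\equiv_S u$.
\end{definition}

\section{Restricting and naming}
For a set $X$ of sorts, an \emph{$X$-vertex} is a vertex whose sort lies in $X$. The members of $\K$ having only $X$-vertices form a retract class $\K|X$.

For $F\in\K$ we define $\K_F$ by taking $Z\cup F$ as the parameters. Its sorts are the isomorphism types over $F$ of one-vertex extensions of $F$ in $\K$. Each refines a sort of $\K$, and the maps $\rho$ are inherited. If $A$ is a configuration for these data, then $F\cup A$ is a configuration for the old data, and its retraction changes no label incident with $F$. Thus $\K_F$ is a retract class, and
\[A\in\K_F\iff F\cup A\in\K.\]
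We use the same letter for a set of sorts and for the set of all their refinements.

\begin{definition}
A set $X$ of sorts is \emph{robust} in $\K$ if $\K_F|X$ is Ramsey for every $F\in\K$. It is \emph{dense} if, whenever $u<w$ in $A\in\K$, one can extend $A$ in $\K$ by an $X$-vertex between $u$ and $w$.
\end{definition}

In the definition of robustness, $F$ may be empty, and it may contain vertices of any sort. Both properties of $X$ pass from $\K$ to $\K_F$ and to $\K|X'$ for $X'\supseteq X$.

\section{Splitting}
Fix a set $Y$ of sorts of $\K$. For $p,q\in Y$, consider the labels which occur in $\K$ on pairs $x<y$ of sorts $p,q$. For two such labels write $\lambda\preceq_{pq}\mu$ if, in every member of $\K$, changing the label of one such pair from $\lambda$ to $\mu$ gives a member of $\K$.

This is a quasi-order. Choose a representative of each of its maximal equivalence classes. Let $\kappa_{pq}$ send each of the labels under consideration to a chosen representative above it, and fix all other labels.

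For $n\geq1$ we define the \emph{split class} $\K^{(n)}$. Replace each sort $p\in Y$ by $n$ copies $(p,1),\dots,(p,n)$. The sorts with second coordinate $i$ form the \emph{layer} $Y^i$. For a pair of sorts $(p,i),(q,i)$ in the same layer use the map $\kappa_{pq}\circ\rho_{pq}$. For every other pair keep the old map.

The new maps are idempotent. To retract a configuration, first apply the old retraction. Then apply $\kappa$ to the pairs inside the layers one at a time, which is allowed by the definition of $\preceq$. So $\K^{(n)}$ is a retract class. Forgetting the layers turns its members into members of $\K$. No new restriction is imposed on a pair unless it lies inside a layer. In particular, robustness and density of a set of sorts disjoint from $Y$ pass from $\K$ to $\K^{(n)}$.

\begin{lemma}[Splitting Lemma]\label{lem:split}\leavevmode
\begin{enumerate}[label=(\arabic*)]
\item\label{split:force} Let $u,w$ be distinct vertices in one layer of $A\in\K^{(n)}$, and let $\rho^+$ denote the maps of $\K^{(n)}$. Then $A$ has an extension in $\K$ which forces $(\rho^+_{uw})^{-1}(d(u,w))$ on $(u,w)$.
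\item\label{split:ramsey} If $\K^{(n)}$ is Ramsey for every $n$, then so is $\K$.
\end{enumerate}
\end{lemma}
\begin{proof}
\ref{split:force} Write $\{u,w\}=\{x<y\}$, let $p,q$ be the sorts of $x,y$, and put $\gamma=d(x,y)$. This label is a chosen representative. For each occurring label $\mu$ with $\gamma\not\preceq_{pq}\mu$, there is an extension of $\{x,y\}$ in $\K$ in which $\gamma$ cannot be changed to $\mu$. Amalgamate $A$ and all these extensions over $\{x,y\}$.

If $\gamma$ can be changed to $\mu$ in the amalgam, then $\gamma\preceq_{pq}\mu$. By maximality the two labels are equivalent, so $\kappa_{pq}(\mu)=\gamma$. Observation~\ref{obs:replace} with $W=\{w\}$ now gives the statement.

\ref{split:ramsey} Let $A,B\in\K$ have $k$ and $m$ $Y$-vertices respectively, where we may assume $k\leq m$. Let $r$ be the number of colours. Choose $n$ so that every $r$-colouring of the $k$-subsets of $\{1,\dots,n\}$ has a homogeneous $m$-subset.

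For an $m$-subset $\sigma$, form $B_\sigma\in\K^{(n)}$ by putting the $Y$-vertices of $B$ into the layers indexed by $\sigma$, one per layer and in increasing order. Define $A_\tau$ for $k$-subsets $\tau$ in the same way. Let $P\in\K^{(n)}$ contain all the $B_\sigma$. Choose $C\in\K^{(n)}$ which is Ramsey for $P$ with respect to all the $A_\tau$ simultaneously.

A colouring of $\Emb(A,C)$, with the layers forgotten, yields a copy of $P$ in which all embeddings of $A_\tau$ have a colour $c(\tau)$ depending only on $\tau$. Choose $\sigma$ homogeneous for $c$. Embeddings preserve the order, so every embedding of $A$ into $B_\sigma$ is an embedding of some $A_\tau$ with $\tau\subseteq\sigma$. Hence $B_\sigma$ is monochromatic.
\end{proof}

\chapter{Adding a determined layer}\label{ch:layer}

Say that $A\in\K$ \emph{fixes} a pair of its vertices if no change of the label of that pair alone gives a member of $\K$. Let $X,Y$ be disjoint sets of sorts. We say that $Y$ is \emph{determined over $X$} if every two-vertex member of $\K|Y$ has an extension by $X$-vertices which fixes that pair. By amalgamation, this property passes from $\K$ to $\K_F$.

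\begin{lemma}[Layer Lemma]\label{lem:layer}
Suppose that $X$ is dense and robust in a retract class $\K$, and that $Y$ is determined over $X$. Then $X\cup Y$ is robust in $\K$.
\end{lemma}
\begin{proof}
The hypotheses pass to $\K_F|(X\cup Y)$. It is therefore enough to prove the following by induction on $k$: whenever $(\K,X,Y)$ satisfies the hypotheses and $X\cup Y$ contains all sorts, every $A\in\K$ with $k$ $Y$-vertices is a Ramsey object.

For $k=0$, take a Ramsey witness for the $X$-part of the given $B$ in $\K|X$. By amalgamation, extend every copy of this $X$-part to a copy of $B$.

Let $k\geq1$. Let $\N$ be the \Fraisse{} limit of $\K$, and let $\chi_0$ be an $r$-colouring of $\Emb(A,\N)$. The group $\Aut(\N)$ acts on the compact space of all such colourings. Choose a minimal nonempty closed invariant subset $\Omega$ of the orbit closure of $\chi_0$. For $E\in\K$, a \emph{valid colouring of $E$} is a colouring of $\Emb(A,E)$ obtained by pulling back a member of $\Omega$ along an embedding $E\to\N$. We need three facts.
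\begin{enumerate}[label=(V\arabic*)]
\item\label{v1} A valid colouring restricts to a valid colouring of any substructure, and extends to a valid colouring of any extension.
\item\label{v2} For every $E\in\K$ there is $C\in\K$ such that each valid colouring of $C$ contains a copy of each valid colouring of $E$.
\item\label{v3} Every valid colouring occurs in $\chi_0$.
\end{enumerate}
Here \ref{v1} follows from homogeneity, and \ref{v3} holds because $\Omega$ lies in the orbit closure of $\chi_0$. For \ref{v2}, minimality implies that each valid colouring of $E$ occurs in each member of $\Omega$. By compactness these occurrences can all be found within one finite $C\subseteq\N$. Homogeneity and invariance give the same property for all copies of $C$.

Let $a$ be the largest $Y$-vertex of $A$. A \emph{pointed structure} is a pair $(D,y)$, where $D\in\K$ and $y\in D$ has the sort of $a$. Call a colour $e$ \emph{attainable} for $(D,y)$ if $D-y$ has an extension $D^+$ by $X$-vertices with this property: for every valid colouring $c$ of $D^+$, some valid colouring of $D$ agrees with $c$ on $D-y$ and gives the colour $e$ to all embeddings sending $a$ to $y$.

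\paragraph{Every pointed structure has an attainable colour.}
Identify $a$ with $y$, and view $A-a$ and $D-y$ as members of $\K_{\{y\}}$. The induction hypothesis for this class gives
\begin{equation}\label{eq:link}
E\longrightarrow(D-y)^{A-a}_r\qquad\text{in }\K_{\{y\}}.
\end{equation}
By adding $X$-vertices to $E$, we can arrange the following for the set $T$ of all its $X$-vertices. For each $Y$-vertex $y'$ of $E$, the structure $T\cup\{y,y'\}$ fixes the pair $\{y,y'\}$, and some vertex of $T$ lies between $y$ and $y'$.

For each embedding $g\colon T\to\N$, choose a vertex $s(g)$ such that $g\cup\{y\mapsto s(g)\}$ is an embedding. If $T\subseteq E'\subseteq E$ and $f\colon E'\to\N$ is an embedding, then
\[f^+=f\cup\{y\mapsto s(f|_T)\}\]
is an embedding of $E'\cup\{y\}$. Indeed, for each $Y$-vertex $y'$ of $E'$, the vertices of $f(T)$ determine both the strict order and the label between $f(y')$ and $s(f|_T)$.

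Fix $\chi\in\Omega$. For each embedding $\alpha\colon A\to E\cup\{y\}$ with $\alpha(a)=y$, put $E_\alpha=T\cup\alpha(A-a)$, and colour $\Emb(E_\alpha,\N)$ by
\[f\longmapsto\chi(f^+\circ\alpha).\]
Each $E_\alpha$ has $k-1$ $Y$-vertices, so it is a Ramsey object in $\K$. Take $C$ from \ref{v2} for $E$. There is then a copy $C'\subseteq\N$ of $C$ such that, for each $\alpha$, all embeddings $E_\alpha\to C'$ have the same colour $e_\alpha$.

Apply \eqref{eq:link} to the colouring $\alpha\mapsto e_\alpha$. We get a copy of $(D,y)$ in $(E\cup\{y\},y)$ on which this colouring has a constant value $e$. Identify $D$ with this copy, and put $D^+=(D-y)\cup T$.

Let $c$ be a valid colouring of $D^+$. Extend it to a valid colouring of $E$, and realise the latter by an embedding $f\colon E\to C'$. Pulling $\chi$ back along $f^+|_D$ gives the required colouring of $D$. So $e$ is attainable.

\paragraph{One colour is attainable for all pointed structures.}
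Attainability passes from $(D,y)$ to a pointed substructure $(D_0,y)$: delete from $D^+$ the $Y$-vertices outside $D_0$, and use \ref{v1}. If every colour failed for some pointed structure, an amalgam of these $r$ structures over $y$ would have no attainable colour. So we can fix a colour $e$ which is always attainable.

\paragraph{Every $B\in\K$ has a valid colouring with constant value $e$.}
We use induction on the number of $Y$-vertices of $B$. If there are none, then $A$ does not embed into $B$. Otherwise let $y$ be the largest one. An embedding of $A$ whose image contains $y$ must send $a$ to $y$.

If $a$ and $y$ have different sorts, apply the induction hypothesis to $B-y$ and use \ref{v1}. If they have the same sort, apply it to the structure $B^+$ witnessing that $e$ is attainable for $(B,y)$. This is possible because $B^+$ has fewer $Y$-vertices than $B$. In both cases we obtain the required colouring of $B$.

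By \ref{v3}, $\chi_0$ has a monochromatic copy of every $B\in\K$. Thus $A$ is a Ramsey object.
\end{proof}

\chapter{Chains of forced labels}\label{ch:depth}

In this chapter $\M$ is hereditarily primitive and orderless. Sorts and linear orders play no role here.

\begin{definition}[Crossings]
Let $u\equiv_\emptyset u'$ be distinct vertices. A \emph{crossing} of $(u,u')$ is a pair $(w,L)$ with $w\in M\setminus\{u,u'\}$ and $L\subseteq\Sigma$ such that
\[d(u,w)\in L\quad\text{and}\quad d(u',w)\notin L.\]
The directed graph $\Gamma(u,u')$ has the crossings as its vertices. It has an arc $(w,L)\to(w_1,L_1)$ if $w\neq w_1$ and there is a finite set $S$ with $u\equiv_S u'$ such that
\[d(v,w_1)\in L_1\ \Longrightarrow\ d(v,w)\in L\qquad\text{for all }v\equiv_S u\text{ outside }\{w,w_1\}.\]
We call $S$ a \emph{witness} of the arc.
\end{definition}

\begin{example}
Consider metric spaces with distances in $\{0,\dots,\delta\}$, and let $2\leq k<\delta$. Place $u',u,w_1,w$ at the points $-1,0,k-1,k$ of a line. The triangle inequality gives an arc $(w,\{1,\dots,k\})\to(w_1,\{1,\dots,k-1\})$ with empty witness. A walk along arcs of this kind must stop, because $k$ decreases.
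\end{example}

\begin{lemma}[Acyclicity Lemma]\label{lem:acyclic}
The graph $\Gamma(u,u')$ has no directed cycle.
\end{lemma}
\begin{proof}
Suppose that the crossings $(w_i,L_i)$, indexed cyclically, form a directed cycle. Choose a witness for each of its arcs, and let $S$ be their union. By \eqref{eq:binary}, $u$ and $u'$ lie in one orbit $O$ over $S$. In particular, $S$ is disjoint from the set $H$ of all the $w_i$. Put
\[R=\{v\in O\setminus H: d(v,w_i)\in L_i\text{ for all }i\}.\]
Then $u\in R$ and $u'\notin R$. For $h\in H$ put
\[R_h=\{v\in O\setminus(H-h): d(v,w_i)\in L_i\text{ for all }i\text{ with }w_i\neq h\}.\]
If $w_i=h$, then $w_{i+1}\neq h$, and for $v\neq h$ the condition at $i+1$ implies the condition at $i$. Therefore $R_h\setminus\{h\}=R$.

The set $R_h$ is invariant under $G_{S\cup(H-h)}$. Hence $gR\mathbin\triangle R$ is finite for each $g$ in this group. The automorphisms $g$ for which $gR\mathbin\triangle R$ is finite form a subgroup of $G$. By Lemma~\ref{lem:gen} this subgroup contains $G_S$.

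Choose $g\in G_S$ with $gu=u'$. The finite set $gR\setminus R$ contains $u'$ and is invariant under $G_{S\cup H\cup gH}$. But $u'\notin S\cup H\cup gH$, so its orbit over this set is infinite. This is a contradiction.
\end{proof}

Put $\Delta=|\Sigma|^2\,2^{|\Sigma|}$.

\begin{lemma}[Bounded Depth Lemma]\label{lem:depth}
The graph $\Gamma(u,u')$ has no directed walk with $\Delta$ arcs.
\end{lemma}
\begin{proof}
The group $G_{\{u,u'\}}$ acts on $\Gamma(u,u')$ with at most $\Delta$ orbits on vertices. So a walk with $\Delta$ arcs passes through a crossing $(w,L)$ and later through a crossing $(w',L)$, where $w$ and $w'$ lie in the same orbit $O$ over $\{u,u'\}$. By Lemma~\ref{lem:acyclic}, $w\neq w'$.

For $x,y\in O$, write $x\rightsquigarrow y$ if there is a walk, possibly without arcs, from $(x,L)$ to $(y,L)$. This relation is reflexive, transitive and $G_{\{u,u'\}}$-invariant, and it is not equality. Hence it is all of $O^2$. In particular $w'\rightsquigarrow w$, which contradicts Lemma~\ref{lem:acyclic}.
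\end{proof}

\chapter{Ramsey expansions}\label{ch:main}

We can now prove the main results.

\begin{theorem}\label{thm:main}
Let $\Cl$ be an amalgamation class in a finite binary language whose \Fraisse{} limit $\M$ is hereditarily primitive and orderless. Then $\oC$ is Ramsey. If $\Aut(\M)$ is transitive, then $\oC$ also has the expansion property.
\end{theorem}

\begin{theorem}\label{thm:iff}
Let $\Cl$ be an amalgamation class of edge-labelled complete graphs with finitely many labels and an infinite \Fraisse{} limit $\M$. The following are equivalent:
\begin{enumerate}[label=(\arabic*)]
\item $\oC$ is Ramsey;
\item $\oC$ is Ramsey and has the expansion property;
\item $\M$ is hereditarily primitive.
\end{enumerate}
\end{theorem}

\section{Repeated splitting}
In this section $\M$ is hereditarily primitive and orderless. Let $X,Y$ be disjoint sets of sorts of a retract class $\K$. Call $(\K,X,Y)$ a \emph{bad triple} if $X$ is dense and robust, but $X\cup Y$ is not robust. We show that bad triples do not exist.

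From a bad triple $(\K_j,X_j,Y_j)$ we construct another. Choose $F_j\in\K_j$ such that
\[\K'_j=(\K_j)_{F_j}|(X_j\cup Y_j)\]
is not Ramsey. By Lemma~\ref{lem:split}\ref{split:ramsey}, we can split $Y_j$ into layers $Y_j^1,\dots,Y_j^n$ so that $\K_{j+1}=(\K'_j)^{(n)}$ is not Ramsey. In $\K_{j+1}$, the set $X_j$ is dense and robust, while the set of all sorts is not robust. So for some $i$ the sets
\[X_{j+1}=X_j\cup Y_j^1\cup\dots\cup Y_j^{i-1},\qquad Y_{j+1}=Y_j^i\]
give a bad triple $(\K_{j+1},X_{j+1},Y_{j+1})$.

Suppose that a bad triple exists, and fix an infinite sequence constructed in this way, starting at $j=0$. Let $Z_j$ be the parameters of $\K_j$, so that $Z_{j+1}=Z_j\cup F_j$. Let $\rho^j$ denote the maps of $\K_j$, which are also those of $\K'_j$.

If $A\in\K_j$ and $i\leq j$, then $(Z_j\setminus Z_i)\cup A$ is naturally a member of $\K_i$. Thus $\rho^i_{uw}$ is defined for distinct $u,w\in A$. Each splitting composes the old maps on the left with further maps, and $\rho^i_{uw}$ is idempotent. Therefore
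\begin{equation}\label{eq:absorb}
\rho^j_{uw}\circ\rho^i_{uw}=\rho^j_{uw}\qquad(i\leq j).
\end{equation}

\begin{definition}[Loose pair]
Let $u,w$ be distinct $Y_j$-vertices of $A\in\K_j$, let $L\subseteq\Sigma$, and put $S=(Z_j\cup A)\setminus\{u,w\}$. We call $(A,u,w,L)$ a \emph{loose pair of level $j$ and depth $t$} if the following hold.
\begin{enumerate}[label=(L\arabic*)]
\item\label{l1} $d(u,w)\in L$, and $(\rho^i_{uw})^{-1}(L)\subseteq L$ for all $i\leq j$.
\item\label{l2} No extension of $A$ in $\K_j$ by $X_j$-vertices forces $L$ on $(u,w)$.
\item\label{l3} Whenever $v\equiv_S v'\equiv_S u$ and $(w,L)$ is a crossing of $(v,v')$, some directed walk with $t$ arcs in $\Gamma(v,v')$ ends at $(w,L)$.
\end{enumerate}
\end{definition}

A label is usually forced by many other labels together, while an arc involves only one. The next lemma isolates a single label and moves the other vertices into the witness of the arc.

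\begin{lemma}[Descent Lemma]\label{lem:descent}
If there is a loose pair of level $j+1$ and depth $t$, then there is one of level $j$ and depth $t+1$.
\end{lemma}
\begin{proof}
Let $(A,u,w,L)$ be the given loose pair. By Lemma~\ref{lem:split}\ref{split:force} and \ref{l1}, some extension $B$ of $A$ in $\K'_j$ forces $L$ on $(u,w)$. Choose $B$ with as few $Y_j$-vertices as possible.

An extension of $A$ in $\K'_j$ by $X_j$-vertices is also an extension in $\K_{j+1}$ by $X_{j+1}$-vertices. So by \ref{l2} there is a $Y_j$-vertex $w_1\in B\setminus A$. Put
\[A_1=F_j\cup(B-w)\in\K_j,\qquad S_1=(Z_{j+1}\cup B)\setminus\{u,w,w_1\}.\]
Note that $S_1=(Z_j\cup A_1)\setminus\{u,w_1\}$. Let $L_1$ be the set of \emph{all} labels $\lambda$ such that
\[d(v,w_1)=\lambda\ \Longrightarrow\ d(v,w)\in L\qquad\text{for all }v\equiv_{S_1}u\text{ outside }\{w,w_1\}.\]
We check that $(A_1,u,w_1,L_1)$ is a loose pair of level $j$ and depth $t+1$.

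\paragraph{Condition \ref{l1}.}
Since $B$ forces $L$ on $(u,w)$, we have $d(u,w_1)\in L_1$. Suppose that $i\leq j$ and $\rho^i_{uw_1}(\lambda)\in L_1$. Take any $v\equiv_{S_1}u$ outside $\{w,w_1\}$ with $d(v,w_1)=\lambda$. Apply Observation~\ref{obs:replace} to $(Z_{j+1}\setminus Z_i)\cup B\in\K_i$ with $W=\{w,w_1\}$. It gives $\tilde v\equiv_{S_1}u$ with
\[d(\tilde v,w_1)=\rho^i_{uw_1}(\lambda),\qquad d(\tilde v,w)=\rho^i_{uw}(d(v,w)).\]
The first of these labels lies in $L_1$, so the second lies in $L$. By \ref{l1} for the given pair, $d(v,w)\in L$. Hence $\lambda\in L_1$.

\paragraph{Condition \ref{l2}.}
Suppose that $A_1\cup T\in\K_j$ forces $L_1$ on $(u,w_1)$, where $T$ is a set of new $X_j$-vertices. By strong amalgamation with $F_j\cup B$ over $A_1$, we may assume that $w\notin T$ and $B\cup T\in\K'_j$.

We claim that $(B-w_1)\cup T$ forces $L$ on $(u,w)$. Let $v\equiv_{S_1\cup T}u$ with $v\neq w$. The orbit of $v$ over $S_1\cup T\cup\{w\}$ is infinite, so we may assume that $v\neq w_1$. Then $d(v,w_1)\in L_1$ by the choice of $T$, and so $d(v,w)\in L$. This proves the claim. But $(B-w_1)\cup T$ extends $A$ and has fewer $Y_j$-vertices than $B$, a contradiction.

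\paragraph{Condition \ref{l3}.}
Let $v\equiv_{S_1}v'\equiv_{S_1}u$, and let $(w_1,L_1)$ be a crossing of $(v,v')$. Since $d(v',w_1)\notin L_1$, there is $v''\equiv_{S_1}u$ outside $\{w,w_1\}$ with
\[d(v'',w_1)=d(v',w_1),\qquad d(v'',w)\notin L.\]
Choose $g\in G_{S_1\cup\{w_1\}}$ with $gv'=v''$. The orbit of $gv$ over $S_1\cup\{w_1,v''\}$ is infinite, so we can also arrange that $gv\neq w$.

Now $d(gv,w_1)=d(v,w_1)\in L_1$, which implies $d(gv,w)\in L$. Thus $(w,L)$ and $(w_1,L_1)$ are both crossings of $(gv,gv')$, and $S_1$ witnesses an arc from the first to the second. The set $S_1$ contains $(Z_{j+1}\cup A)\setminus\{u,w\}$. So \ref{l3} for the given pair provides a walk with $t$ arcs in $\Gamma(gv,gv')$ ending at $(w,L)$. Append the new arc and apply $g^{-1}$. The result is a walk with $t+1$ arcs in $\Gamma(v,v')$ ending at $(w_1,L_1)$.
\end{proof}

\begin{corollary}\label{cor:nobad}
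There is no bad triple.
\end{corollary}
\begin{proof}
Suppose otherwise, and consider the sequence above. By Lemma~\ref{lem:layer}, $Y_\Delta$ is not determined over $X_\Delta$ in $\K_\Delta$. So there is $A=\{u,w\}\in\K_\Delta|Y_\Delta$ such that no extension by $X_\Delta$-vertices fixes this pair. Put
\[L=(\rho^\Delta_{uw})^{-1}(d(u,w)).\]
Condition \ref{l1} follows from \eqref{eq:absorb}. The only fixed point of $\rho^\Delta_{uw}$ in $L$ is $d(u,w)$, so an extension forcing $L$ would fix the pair. This gives \ref{l2}. Hence $(A,u,w,L)$ is a loose pair of level $\Delta$ and depth $0$.

Applying Lemma~\ref{lem:descent} $\Delta$ times gives a loose pair $(A_*,u,w_*,L_*)$ of level $0$ and depth $\Delta$. Let $S_*=(Z_0\cup A_*)\setminus\{u,w_*\}$. By \ref{l2}, $A_*$ itself does not force $L_*$. So there is $u'\equiv_{S_*}u$ such that $(w_*,L_*)$ is a crossing of $(u,u')$. By \ref{l3}, $\Gamma(u,u')$ has a walk with $\Delta$ arcs, contrary to Lemma~\ref{lem:depth}.
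\end{proof}

\section{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Add to $\M$ a countably infinite set $P$ of new vertices, marked by a new unary predicate and lying in no other relation. The result is homogeneous, with automorphism group $G\times\operatorname{Sym}(P)$. It is again hereditarily primitive and orderless, so the preceding results apply to it.

Let $\K$ be its retract class with no parameters, one sort for each orbit of vertices, and all maps $\rho$ equal to the identity. Thus $\K$ consists of all ordered finite substructures. Let $X$ consist of the sort $P$, and let $Y$ contain the other sorts.

Clearly $X$ is dense. For $F\in\K$, a member of $\K_F|X$ is just a finite linear order divided into $|F|+1$ consecutive, possibly empty, intervals. These form a Ramsey class by the product Ramsey theorem, so $X$ is robust. By Corollary~\ref{cor:nobad}, $X\cup Y$ is robust, and in particular $\K$ is Ramsey. Deleting the vertices of $P$ from the Ramsey witnesses shows that $\oC$ is Ramsey.

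For the expansion property we return to the original $\M$ and assume that $G$ is transitive. We adapt the standard argument which colours pairs by comparing two orders, as used in~\cite{Kon18}. For each label $\lambda$, reachability along pairs of label $\lambda$ is an invariant quasi-order on $M$ other than equality. Hence it is all of $M^2$, and there is a closed directed walk with all labels $\lambda$.

Given $B\in\Cl$, choose $B_1\in\oC$ containing all orderings of $B$, all three-vertex members of $\oC$, and such a closed walk for each label. Choose $(C,<)\in\oC$ which is Ramsey for $B_1$ with respect to all two-vertex structures and two colours.

Let $\prec$ be any linear order on $C$. Colour a pair $x<y$ by $+$ if $x\prec y$, and by $-$ otherwise. On some copy of $B_1$ this colour is a function $\varepsilon(d(x,y))$. If $\varepsilon(\lambda)=+$ and $\varepsilon(\lambda^{-1})=-$, then $x\prec y$ whenever $d(x,y)=\lambda$ in this copy. The closed walk rules this out. So $\varepsilon(\lambda)=\varepsilon(\lambda^{-1})$ for every $\lambda$.

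Suppose that both signs occur. The labels of sign $+$ define an invariant graph on $M$ which is connected, by primitivity, and is not complete. It contains an induced path $x,y,z$. A copy of this triple in $B_1$, ordered as $x<y<z$, would satisfy $x\prec y\prec z\prec x$. Hence $\varepsilon$ is constant, and on the copy of $B_1$ the order $\prec$ is either $<$ or its reverse. In both cases $(C,\prec)$ contains all orderings of $B$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:iff}]
As $\M$ is orderless, (3) implies (2) by Theorem~\ref{thm:main}. Clearly (2) implies (1). Assume (1).

The group $G$ is transitive on an infinite set. By Neumann's lemma (see~\cite{Cameron}), any finite set can therefore be moved off any other. So $\oC$ has the joint embedding property, and by Theorem~\ref{thm:nes} it has the amalgamation property. Given $B_1,B_2\in\Cl$ extending a nonempty $A$, order $B_1\setminus A$ below $A$ and $B_2\setminus A$ above $A$. Any ordered amalgam is then strong. Hence $\Cl$ has strong amalgamation, and all orbits over finite sets are infinite.

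Suppose that an orbit $O$ over $S$ has a nontrivial proper $G_S$-invariant equivalence relation $\sim$. Let $(\M,<)$ be the limit of $\oC$. By Theorem~\ref{thm:kpt}, the open subgroup $H=\Aut(\M,<)_S$ is extremely amenable. So $H$ fixes a point $\prec$ of the compact space of linear orders on $O$ in which all $\sim$-classes are intervals.

Choose $x,x_0,y\in O$ with $x\neq x_0$, $x\sim x_0$ and $x\not\sim y$. Choose $x'\neq x$ in the orbit of $x$ over $S\cup\{x_0,y\}$. Then $x'\sim x$ and $d(x,y)=d(y,x')$. Since $\oC$ contains all orderings, we may move $x,y,x'$ by an element of $G_S$ so that $S<x<y<x'$. The pairs $(x,y)$ and $(y,x')$ now lie in the same $H$-orbit. Therefore $y$ lies between $x$ and $x'$ in $\prec$, which contradicts the choice of $\prec$.
\end{proof}

\begin{corollary}
Let $\M$ be a transitive, hereditarily primitive and orderless homogeneous structure in a finite binary language. The universal minimal flow of $\Aut(\M)$ is the space of all linear orders on $M$. In particular, $\Aut(\M)$ is amenable and uniquely ergodic.
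\end{corollary}
\begin{proof}
The first statement follows from Theorems~\ref{thm:main} and~\ref{thm:kpt}. The uniformly random order is an invariant probability measure on this flow, which gives amenability.

Jahel and Tsankov~\cite{JT} proved that, for a transitive $\omega$-categorical structure with no algebraicity and weak elimination of imaginaries, the flow of linear orders either has a fixed point or has exactly one invariant probability measure. Their hypotheses hold by Lemma~\ref{lem:gen}. There is no fixed point because $\M$ is orderless.
\end{proof}

\chapter{Conclusion}

We characterised the amalgamation classes of edge-labelled complete graphs whose linear orderings form a Ramsey class. In particular, the Ramsey theorem of~\cite{Kon18} is equivalent to the hereditary primitivity of the classes considered there. The triangle inequality, the special shape of Cherlin's constraints and even the finiteness of the set of forbidden substructures are not needed for such a theorem.

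The argument relies on the language being binary in two main ways. A single label can be changed without affecting any other pair, which makes splitting possible. And by \eqref{eq:binary} the witnesses of different arcs can be merged, which rules out cycles.

\section{Future work}
Question~\ref{q:binary} remains open for structures with algebraicity, definable equivalence relations or definable partial orders. The known examples suggest that one should add convex orders, linear extensions and unary predicates. Chapters~\ref{ch:retract} and~\ref{ch:layer} need only strong amalgamation, so they remain available for many such structures. The main difficulty is that the graphs $\Gamma(u,u')$ can then have arbitrarily long walks.

The classes in~\cite{Kon18} also have the extension property for partial automorphisms (EPPA). Our proof adds the layers in a fixed order and so does not preserve symmetries. It leaves the following question open.

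\begin{question}
Does every amalgamation class of edge-labelled complete graphs with finitely many labels and a hereditarily primitive limit have EPPA?
\end{question}

\begin{thebibliography}{ABH+17}

\bibitem[ABH+17]{Aranda} A.~Aranda, D.~Bradley-Williams, J.~Hubi\v cka, M.~Karamanlis, M.~Kompatscher, M.~Kone\v cn\'y and M.~Pawliuk. Ramsey expansions of metrically homogeneous graphs. arXiv:1707.02612, 2017.

\bibitem[AH78]{AH} F.~G. Abramson and L.~A. Harrington. Models without indiscernibles. \emph{Journal of Symbolic Logic}, 43:572--600, 1978.

\bibitem[BHK26]{BHK} M.~Bodirsky, J.~Hubi\v cka and M.~Kone\v cn\'y. A counterexample to the Ramsey expansion conjecture. arXiv:2612.28215, 2026.

\bibitem[BPT13]{BPT} M.~Bodirsky, M.~Pinsker and T.~Tsankov. Decidability of definability. \emph{Journal of Symbolic Logic}, 78:1036--1054, 2013.

\bibitem[Cam90]{Cameron} P.~J. Cameron. \emph{Oligomorphic Permutation Groups}. Cambridge University Press, 1990.

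\bibitem[Che22]{Cherlin} G.~Cherlin. \emph{Homogeneous Ordered Graphs, Metrically Homogeneous Graphs, and Beyond}. Cambridge University Press, 2022.

\bibitem[EHN19]{EHN} D.~M. Evans, J.~Hubi\v cka and J.~Ne\v set\v ril. Automorphism groups and Ramsey properties of sparse graphs. \emph{Proceedings of the London Mathematical Society}, 119:515--546, 2019.

\bibitem[HK26]{HK} J.~Hubi\v cka and M.~Kone\v cn\'y. Twenty years of Ne\v set\v ril's classification programme of Ramsey classes. \emph{Computer Science Review}, 59:100814, 2026.

\bibitem[HN19]{HN} J.~Hubi\v cka and J.~Ne\v set\v ril. All those Ramsey classes (Ramsey classes with closures and forbidden homomorphisms). \emph{Advances in Mathematics}, 356:106791, 2019.

\bibitem[JT22]{JT} C.~Jahel and T.~Tsankov. Invariant measures on products and on the space of linear orders. \emph{Journal de l'\'Ecole polytechnique, Math\'ematiques}, 9:155--176, 2022.

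\bibitem[Kon18]{Kon18} M.~Kone\v cn\'y. \emph{Combinatorial Properties of Metrically Homogeneous Graphs}. Bachelor thesis, Charles University, 2018. arXiv:1805.07425.

\bibitem[Kon19]{Kon19} M.~Kone\v cn\'y. \emph{Semigroup-valued Metric Spaces}. Master thesis, Charles University, 2019. arXiv:1810.08963.

\bibitem[KPT05]{KPT} A.~S. Kechris, V.~G. Pestov and S.~Todor\v cevi\'c. \Fraisse{} limits, Ramsey theory, and topological dynamics of automorphism groups. \emph{Geometric and Functional Analysis}, 15:106--189, 2005.

\bibitem[Ne\v s05]{Nes05} J.~Ne\v set\v ril. Ramsey classes and homogeneous structures. \emph{Combinatorics, Probability and Computing}, 14:171--189, 2005.

\bibitem[Ne\v s07]{Nes07} J.~Ne\v set\v ril. Metric spaces are Ramsey. \emph{European Journal of Combinatorics}, 28:457--468, 2007.

\bibitem[NR77]{NR77} J.~Ne\v set\v ril and V.~R\"odl. Partitions of finite relational and set systems. \emph{Journal of Combinatorial Theory, Series A}, 22:289--312, 1977.

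\bibitem[NR89]{NR89} J.~Ne\v set\v ril and V.~R\"odl. The partite construction and Ramsey set systems. \emph{Discrete Mathematics}, 75:327--334, 1989.

\bibitem[NW83]{NW} R.~Nowakowski and P.~Winkler. Vertex-to-vertex pursuit in a graph. \emph{Discrete Mathematics}, 43:235--239, 1983.

\end{thebibliography}

\end{document}
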